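\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{notations}{Notations}
\newtheorem*{convnot}{Conventions and notations}
\newtheorem*{plan}{Plan of the paper}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Ztt}{\Z[t^{\pm1}]}
\newcommand{\Al}{\mathfrak A}
\newcommand{\bl}{\mathfrak b}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\K}{\mathcal K}
\newcommand{\PP}{\mathcal P}
\newcommand{\CC}{\mathsf C}
\newcommand{\tC}{\widetilde C_2}
\newcommand{\Kri}{\mathrm{Kri}}
\newcommand{\Les}{\mathrm{Les}}
\newcommand{\LMO}{\mathrm{LMO}}
\newcommand{\KKT}{\mathrm{KKT}}
\newcommand{\aug}{\mathrm{aug}}
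\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\adj}{adj}

\title[Stable universality and Lescop's conjecture]{Stable universality of the Kricker invariant and Lescop's conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Audoux and Moussard constructed a universal finite type invariant of null-homologous knots in rational homology $3$--spheres, and showed that the Kricker and Lescop invariants agree on the associated graded space. We lift this comparison from the graded space to the knots themselves: the Lescop invariant is obtained from the Kricker invariant by a fixed automorphism of the diagram algebra and a factor which depends only on the Alexander polynomial. This proves Lescop's conjecture that the two invariants are equivalent, under a weaker hypothesis than the conjectured one. Their two-loop parts are equal, whereas their three-loop parts differ on the trefoil. The same method shows that the LMO and Kontsevich--Kuperberg--Thurston invariants are equivalent on all rational homology $3$--spheres.
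\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A null-homologous knot in a rational homology sphere has two invariants with values in beaded trivalent graphs. The Kricker invariant $Z^\Kri$ \cite{Kri,GK1,M3} is computed from the Kontsevich integral of a surgery presentation. The Lescop invariant $Z^\Les$ \cite{Les1,Les2} counts configurations of graphs in the knot exterior. Lescop conjectured in \cite{Les2} that they are \emph{equivalent}, that is, that they distinguish the same knots among those with any given Blanchfield form. She also suggested in \cite{Les1} that their two-loop parts could be equal.

The approach to this conjecture has been through finite type invariants with respect to null LP--surgeries. The equivalence is known when the Alexander polynomial is trivial and the order of the first homology group of the manifold is fixed \cite{GR,Les2,M4}, and in low degrees for some other Blanchfield modules \cite{M4,AM1}. For an arbitrary Blanchfield module, the best result is due to Audoux and Moussard \cite{AM2}. They construct an invariant $\tilde Z$ whose augmented version is universal, they prove that $Z^\Kri=\psi\circ\tilde Z$ for an explicit map $\psi$, and they show that $Z^\Les=\psi\circ\tilde Z$ \emph{on the graded space} of the theory.

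Two obstacles separate this from the conjecture. First, $\psi$ is not injective in general \cite{AM1}, so the lower order terms of $Z^\Les$ might detect its kernel. Second, these terms might involve the order of the first homology group, which the splitting formulas do not exclude. The second obstacle is already present for the LMO and Kontsevich--Kuperberg--Thurston (KKT) invariants of manifolds \cite{M2}. We remove both.

\begin{notations}
A \emph{pair} $P=(M,K)$ is a $\Q$SK--pair in the sense of \cite{AM2}: $M$ is an oriented rational homology $3$--sphere, or $\Q$--sphere, and $K$ is an oriented knot, trivial in $H_1(M;\Z)$. Its Alexander polynomial $\Delta_P$ is normalized to be symmetric with $\Delta_P(1)=1$. Throughout, $\delta$ is the annihilator of the rational Alexander module of some pair. We write $\K_\delta$ for the monoid, under connected sum, of the pairs whose Alexander module is killed by $\delta$. On $\K_\delta$, both invariants take values in a diagram algebra $\A(\delta)$, graded by the number of vertices. Their logarithms $z^\Kri$ and $z^\Les$ lie in its connected part $\PP(\delta)=\prod_n\PP_n(\delta)$.
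\end{notations}

\begin{theorem}\label{thmain}
There are a unique continuous linear map $\Theta:\PP(\delta)\to\PP(\delta)$ which does not lower degrees, and a unique $\PP(\delta)$--valued function $F$ of the Alexander polynomial with $F(\Delta\Delta')=F(\Delta)+F(\Delta')$, such that
\[ z^\Les(P)=\Theta\big(z^\Kri(P)\big)+F(\Delta_P)\qquad\text{for all }P\in\K_\delta. \]
The map $\Theta-\mathrm{id}$ raises degrees by positive multiples of $4$, so that $\Theta$ is invertible, and $F$ is concentrated in degrees divisible by $4$.
\end{theorem}

Extending $\Theta$ to an algebra automorphism of $\A(\delta)$, we get
\[ Z^\Les=\exp\big(F(\Delta)\big)\sqcup\big(\Theta\circ\psi\circ\tilde Z\big). \]
This identity holds on pairs, and the identity of \cite{AM2} is its associated graded.

\begin{corollary}\label{corLescop}
Let $P,P'\in\K_\delta$ have the same Alexander polynomial. For every $n$, we have $Z^\Kri_{\le n}(P)=Z^\Kri_{\le n}(P')$ if and only if $Z^\Les_{\le n}(P)=Z^\Les_{\le n}(P')$. In particular, Lescop's conjecture holds. Moreover, the two-loop parts $Z_2^\Les$ and $Z_2^\Kri$ are equal on all pairs.
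\end{corollary}

Neither the Blanchfield form nor $|H_1(M;\Z)|$ has to be fixed here. The correction term in the theorem, and the remaining hypothesis in the corollary, cannot be dropped.

\begin{theorem}\label{thsharp}
For $\delta=t-1+t^{-1}$, we have $F_4(\delta)\ne0$. Hence $Z^\Les_4\ne Z^\Kri_4$ on the trefoil in $S^3$. For every $n$, there are two pairs in $\K_\delta$ with the same $Z^\Kri_{\le n}$ and different $Z^\Les_4$.
\end{theorem}

For manifolds without knots, no correction term is left.

\begin{theorem}\label{thKKT}
There is a linear automorphism $\Theta_0$ of the space of connected unbeaded diagrams, such that $\Theta_0-\mathrm{id}$ raises degrees and $\log Z^\KKT(M)=\Theta_0\big(\log Z^\LMO(M)\big)$ for every $\Q$--sphere $M$.
\end{theorem}

The proof has two parts. We first show that the information contained in $\tilde Z$ and missing from $Z^\Kri$ is destroyed by connected sums, so that the augmented Kricker invariant is universal among \emph{additive} finite type invariants (Theorem~\ref{thadditive}). This rests on a stable range theorem of Moussard \cite{M4}, and it leaves undetermined a function of the Blanchfield module and of $|H_1(M;\Z)|$. To control this function, we prove that the Lescop invariant depends rationally on the number of twists in suitable families (Proposition~\ref{proprational}). We use the cut-and-paste point of view of Kuperberg--Thurston \cite{KT} and Lescop \cite{Les2}, but for surgeries which do not preserve Lagrangians. A reduction to lens spaces for multiplicative invariants, in the same spirit as ours, appears in \cite{KLO}.

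We do not compute $\Theta$ beyond degree $4$. We also leave open whether two pairs with different Alexander polynomials can have the same Kricker invariant in all degrees and different Lescop invariants.

\begin{plan}
Section~\ref{secback} collects the known results that we use. Additive invariants are described in Section~\ref{secadd}, and twisting families are studied in Section~\ref{sectwist}. Theorems~\ref{thmain}, \ref{thsharp} and~\ref{thKKT} are proved in Sections~\ref{seccomp}, \ref{sectrefoil} and~\ref{secspheres} respectively.
\end{plan}

\begin{convnot}
We set $\Lambda=\Q[t^{\pm1}]$. Chains and homology have rational coefficients unless otherwise stated. For a matrix $A$, we set $A^*(t)={}^tA(t^{-1})$, and $\adj A$ is the adjugate matrix.
\end{convnot}

\section{Background on the two invariants}\label{secback}

\subsection{Filtration and diagram spaces}

We follow \cite[Section~2]{AM2}. Let $(\Al,\bl)$ be a Blanchfield module with annihilator $\delta$. The pairs with this Blanchfield module span a $\Q$--vector space $\F_0(\Al,\bl)$. The alternating sums defined by $n$ disjoint null LP--surgeries span a subspace $\F_n$, and $\G_n=\F_n/\F_{n+1}$. An invariant has \emph{degree at most $n$} if it vanishes on all the spaces $\F_{n+1}$.

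The algebra $\A(\delta)$ is spanned by trivalent graphs with edges labeled in $\frac1\delta\Lambda$, modulo the relations AS, IHX, LE, OR and Hol. It is the completed symmetric algebra of $\PP(\delta)$. When the annihilator $\delta'$ of a pair divides $\delta$, we send its invariants to $\A(\delta)$ by the natural map $\A(\delta')\to\A(\delta)$. Adding isolated vertices $\bullet_p$ of degree $1$, indexed by the primes, gives $\A^\aug(\delta)$. For $Z=Z^\Kri$ or $Z^\Les$, one sets
\[ Z^\aug(M,K)=Z(M,K)\sqcup\exp\Big(-\sum_p v_p\big(|H_1(M;\Z)|\big)\,\bullet_p\Big). \]
There are also a space $\A^\aug(\Al,\bl)$ and graded maps $\varphi:\A^\aug(\Al,\bl)\to\G(\Al,\bl)$ and $\psi:\A^\aug(\Al,\bl)\to\A^\aug(\delta)$. We only need the following properties.

\begin{theorem}\label{thknown}
Let $Z$ be $Z^\Kri$ or $Z^\Les$.
\begin{enumerate}
\item $Z$ is the exponential of a series of connected diagrams, and it is multiplicative under connected sum \cite{GK1,Les2,M3}.
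\item $\varphi_n$ is surjective, $Z_n^\aug$ vanishes on $\F_{n+1}$, and $Z_n^\aug\circ\varphi_n=\psi_n$ \cite[Theorems~2.7 and~2.10]{M4}.
\item If $(\Al,\bl)$ is a direct sum of $N\ge 3n/2$ isomorphic Blanchfield modules, then $\psi_k$ is an isomorphism for $k\le n$ \cite[Theorem~2.12]{M4}.
\end{enumerate}
\end{theorem}

The last point is stated in \cite{M4} without isolated vertices; the map $\psi$ leaves these unchanged. By the first point, $z_n$ is the connected part of $Z_n$. Thus $z_n$ is additive and has degree at most $n$.

\subsection{The Kricker invariant}\label{subKri}

Let $V$ be the exterior of the unknot in $S^3$. A pair is presented by surgery on a framed link $L\subset V$ with null-homologous components. The equivariant linking matrix $W$ of $L$ is hermitian over $\Ztt$. The Alexander module is presented by ${}^tW$, the Blanchfield form is given by $-W^{-1}$, and $|H_1(M;\Z)|=|\det W(1)|$ \cite{M1}. In particular, matrices which are congruent over $\Lambda$ define isomorphic Blanchfield modules.

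After normalization and symmetrization, the Kontsevich integral of $L$, with beads recording the winding around the unknot, has the form $\exp(\frac12W)\sqcup H$. Here $W$ is viewed as a sum of struts and $H$ has no strut. To get $Z^\Kri$, one glues the legs of $H$ in pairs using $-W^{-1}$, and multiplies by a constant determined by the size and the signature of $W(1)$; see \cite[Section~5]{AM2}. We use an even rational associator. Setting $t=1$ in the beads gives the LMO invariant $Z^\LMO(M)$, in the multiplicative normalization of the Aarhus integral.

\subsection{The Lescop invariant}\label{subLes}

We recall the construction of \cite{Les1,Les2}. Let $E$ be the exterior of $K$, and let $f:E\to\R/\Z$ induce the infinite cyclic covering $\tilde E$. Identify the lift of a collar of $\partial E$ with $\{1\le|z|\le2\}\times\R\subset\mathbb C\times\R$, so that the lift $\tilde f$ is the height. Let $\tau:TE\to\R^3$ be a parallelization which is standard on this collar.

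Let $\widetilde{E^2}$ be the quotient of $\tilde E^2$ by the diagonal action of $\Z$. It is an infinite cyclic covering of $E^2$, in which the diagonal lifts to \emph{sheets} indexed by $\Z$. Blowing up these sheets gives a manifold $\tC(E)$, where each sheet is replaced by a copy of the unit tangent bundle $UE$. We write $UE$ for the copy of index $0$.

A map $\pi_\tau:\partial\tC(E)\to S^2$ is defined as follows. It is given by $\tau$ on $UE$, and it is vertical on the other copies. If one of the two points is in $\partial\tilde E$, it is the direction from the first point to the second in $\R^3$. For this purpose a point $x$ far from the boundary is replaced by $(0,\tilde f(x))$, with a fixed affine interpolation in the collar.

Fix an even $n>0$. For $1\le i\le 3n/2$, choose generic vectors $v_i\in S^2$ with height in $(0,\frac1{50})$, and disjoint meridians $\mu_i=\{z_i\}\times\R/\Z$ with $|z_i|=1$. Set $J_\Delta=t\Delta'/\Delta$. Lescop proves that the cycle
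\begin{equation}\label{eqb}
b_i=\delta(t)\,\pi_\tau^{-1}(v_i)-\delta(t)J_\Delta(t)\,UE|_{\mu_i}
\end{equation}
bounds a $4$--chain $G_i$ of $\tC(E)$, transverse to the boundary. We call such a chain a \emph{propagator}.

Let $\Gamma$ be a connected trivalent graph with $n$ numbered vertices and with numbered oriented edges. A \emph{solution} is a configuration of its vertices in $E$ such that, for each $i$, the ends of the $i$--th edge lift to a point of $G_i$. For propagators in general position, the solutions are transverse and finite in number, and there is none in the boundary of the compactified configuration space. They are counted with their signs and multiplicities, and the lifts determine beads $t^k/\delta$ on the edges. Summing over $\Gamma$, with universal rational coefficients, gives $I_n(G_1,\dots,G_{3n/2})\in\PP_n(\delta)$. Lescop's theorem is that
\begin{equation}\label{eqLes}
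z_n^\Les=I_n(G_1,\dots,G_{3n/2})-\tfrac14\,p_1(\tau)\,\alpha_n
\end{equation}
does not depend on the choices. The anomaly $\alpha_n$ is a constant, which vanishes when $4\mid n$. The integer $p_1(\tau)$ is the Pontrjagin number of $\tau$, extended in a fixed way to the $0$--surgery on $K$. For a cobordism $Y$ from $\tau$ to $\tau'$, the difference $p_1(\tau')-p_1(\tau)$ is the relative Pontrjagin number of $Y$ minus $3\sign Y$.

\begin{lemma}\label{lemmirror}
Both invariants satisfy $z_n(-M,-K)=(-1)^{n/2}z_n(M,K)$.
\end{lemma}
\begin{proof}
The exterior of $(-M,-K)$ is $-E$, with the same generator $t$. For $z^\Les$, compose the collar embedding, $\tau$ and the $v_i$ with complex conjugation. This changes $b_i$ into $-b_i$, so we can use the propagators $-G_i$, and $I_n$ is multiplied by $(-1)^{3n/2}$. The number $p_1(\tau)$ changes sign, and $\alpha_n=0$ when $n/2$ is even.

For $z^\Kri$, change all the crossings of $L$. Since the associator is even, $W$ becomes $-W$, and a term of $H$ with $n$ trivalent vertices and $2u$ legs is multiplied by $(-1)^{n/2+u}$. The gluing contributes $(-1)^u$. The same applies to the $\pm1$--framed unknots which define the normalization.
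\end{proof}

\section{Stable universality}\label{secadd}

In this section, $Z=Z^\Kri$ and $z=z^\Kri$.

\begin{proposition}\label{propstable}
Let $(\Al,\bl)$ have annihilator $\delta$, and let $x\in\F_0(\Al,\bl)$. Then $Z^\aug_{\le n}(x)=0$ if and only if $x\sharp Q\in\F_{n+1}$ for some $Q\in\K_\delta$.
\end{proposition}
\begin{proof}
We have $Z^\aug(x\sharp Q)=Z^\aug(x)\sqcup Z^\aug(Q)$, and $Z^\aug(Q)$ is invertible. So the condition is sufficient.

Conversely, assume $Z^\aug_{\le n}(x)=0$. Let $Q$ have Blanchfield module $(\Al,\bl)^{\oplus(N-1)}$ with $N>3n/2$, and set $y=x\sharp Q$. Suppose that $y\in\F_k$ with $k\le n$. Its class in $\G_k$ is $\varphi_k(D)$ for some $D$, and $\psi_k(D)=Z_k^\aug(y)=0$. By Theorem~\ref{thknown}(3), $D=0$, so $y\in\F_{k+1}$. By induction, $y\in\F_{n+1}$.
\end{proof}

Let $\K_\delta^\Q$ be the Grothendieck group of $\K_\delta$, tensored with $\Q$. Define $\mathcal B$ in the same way from the monoid of Blanchfield modules killed by $\delta$, and $\mathcal R$ from the multiplicative monoid of positive integers. The invariants $z_{\le n}$, $|H_1(M;\Z)|$ and $(\Al,\bl)$ define a linear map
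\[ \Phi_n:\K_\delta^\Q\to\PP_{\le n}(\delta)\oplus\mathcal R\oplus\mathcal B. \]

\begin{theorem}\label{thadditive}
The map $\Phi_n$ is surjective. Every additive invariant $\lambda$ of degree at most $n$ on $\K_\delta$, with values in a $\Q$--vector space, can be written uniquely as
\[ \lambda=\ell(z_{\le n})+c\big(|H_1(M;\Z)|\big)+g(\Al,\bl), \]
where $\ell$ is linear, $c(kk')=c(k)+c(k')$, and $g$ is additive under direct sum. If $\lambda=z_n^\Les$, then $\ell$ is the identity on $\PP_n(\delta)$.
\end{theorem}
\begin{proof}
Using trivial knots in lens spaces, we see that $\K_\delta^\Q$ maps onto $\mathcal R\oplus\mathcal B$. Let $D\in\PP_k(\delta)$ with $2\le k\le n$. By Theorem~\ref{thknown}, for a suitable Blanchfield module, there is $x_D\in\F_k$ with $z_k(x_D)=z_k^\Les(x_D)=D$. All invariants of degree less than $k$ vanish on $x_D$. Hence $\Phi_n(x_D)=(D+\text{higher terms},0,0)$. This proves that $\Phi_n$ is surjective, and so the decomposition is unique. Evaluating it on $x_D$ for $k=n$ gives the last assertion.

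It remains to see that $\lambda$ vanishes on $\ker\Phi_n$. An element of this kernel has a non-zero multiple of the form $P-P'$, where $P$ and $P'$ have the same $z_{\le n}$, the same $|H_1|$, and Blanchfield modules which become isomorphic after adding a common summand. Take the connected sum of both with a suitable pair. We may then assume that their Blanchfield modules are isomorphic, with annihilator exactly $\delta$. Now $Z^\aug_{\le n}(P-P')=0$, so $(P-P')\sharp Q\in\F_{n+1}$ for some $Q$. Thus
\[ \lambda(P)-\lambda(P')=\lambda(P\sharp Q)-\lambda(P'\sharp Q)=0.\qedhere \]
\end{proof}

\section{Behaviour under twisting}\label{sectwist}

\subsection{Twisting families}

An \emph{admissible line} is a family $W_q=W+2qU$, $q\in\Z$, of hermitian matrices of size $m$ over $\Ztt$ such that:
\begin{itemize}
\item $\det W_q=d(q)\Delta(t)$, where $\Delta(1)=1$ and $d$ is a polynomial without integer zero;
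\item $\delta W_q^{-1}$ has entries in $\Lambda$ for all $q$;
\item the signature of $W_q(1)$ does not depend on $q$.
\end{itemize}

We realize such a line as follows. Write $U=\sum_j\epsilon_j\zeta_j\zeta_j^*$, where $\epsilon_j=\pm1$ and the $\zeta_j$ are columns over $\Ztt$. This is possible because $\zeta\eta^*+\eta\zeta^*=(\zeta+\eta)(\zeta+\eta)^*-\zeta\zeta^*-\eta\eta^*$. Choose a surgery link $L\subset V$ with matrix $W$, by adding clasps and framings to an unlink. Let $C_j$ be the boundaries of small disjoint disks in $V\setminus L$. Push fingers of $L$ through these disks so that the equivariant linking numbers of $L$ with $C_j$ form the column $\zeta_j$. This is an isotopy of $L$ in $V$, so it preserves $W$.

Let $L_q$ be the framed link obtained by giving $2q\epsilon_j$ full twists to the strands which cross the $j$--th disk, for all $j$. Its matrix is $W_q$. It presents a pair $P_q\in\K_\delta$ with Alexander polynomial $\Delta$.

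A map $r$ from $\Z$ to a vector space is \emph{rational} if $e(q)r(q)$ is a polynomial in $q$ for some $e\in\Q[q]$ without integer zero. Sums and linear images of rational maps are rational. A rational map which is constant on an infinite set is constant.

\begin{proposition}\label{proprational}
For every $n$, the maps $q\mapsto z_n^\Kri(P_q)$ and $q\mapsto z_n^\Les(P_q)$ from $\Z$ to $\PP_n(\delta)$ are rational.
\end{proposition}

By additivity, we may take the connected sum of all the $P_q$ with a fixed pair. We thus assume in the proof that their annihilator is exactly $\delta$.

\begin{proof}[Proof for the Kricker invariant]
By the cabling formula \cite{LM}, the twists insert factors $\exp(q\epsilon_j\gamma_j)$ in the Kontsevich integral, where $\gamma_j$ is the cable of an isolated chord. Hence the part of $\exp(\frac12W_q)\sqcup H_q$ with a given total number of vertices is polynomial in $q$, and the same holds for $H_q$. A diagram without strut which has at most $n$ trivalent vertices has at most $3n$ legs. So the part of $H_q$ which contributes to $Z_n^\Kri$ is polynomial in $q$. The matrix $d(q)W_q^{-1}=\Delta^{-1}\adj W_q$ is polynomial in $q$. Its values, hence its coefficients, have entries in $\frac1\delta\Lambda$. Finally, the gluing is multilinear and the normalization is independent of $q$.
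\end{proof}

\subsection{A cube of knot exteriors}\label{subcube}

For the Lescop invariant, we shall prove that a high finite difference of $d(q)^{3n}z_n^\Les(P_q)$ vanishes. Fix $q_0\in\Z$ and $N\ge1$. Any map from $\{0,1\}^N$ to a vector space is uniquely a polynomial which is affine in each variable. We say that it has \emph{bounded degree} if its total degree is bounded in terms of $m$ and $n$ only, independently of $N$ and $q_0$.

Take $N$ unlinked parallel copies $C_{j,1},\dots,C_{j,N}$ of each $C_j$. For $s\in\{0,1\}^N$, let $E_s$ be obtained from $V$ by surgery on $L_{q_0}$ and by $(-\epsilon_j/2)$--surgery on the $C_{j,l}$ such that $s_l=1$. Then $E_s$ is the exterior of $P_q$, where from now on
\[ q=q_0+|s|,\qquad |s|=s_1+\dots+s_N. \]

Let $a$ range over the components of $L_{q_0}$ and all the $C_{j,l}$, and let $X\subset V$ be the complement of their closed tubular neighborhoods. Then $E_s$ is the union of $X$ and of disjoint open solid tori $A_a$, each of which meets $X$ in a thickened torus. If $a=C_{j,l}$, there are two versions of $A_a$, according to the value of $s_l$. Otherwise there is only one. We call $X$ and all these solid tori the \emph{pieces}.

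Choose $f$ once for all on $X$, constant on each $A_a\cap X$, and extend it by constants. Choose Riemannian metrics on the pieces which agree on the overlaps.

\begin{lemma}\label{lemtau}
There are parallelizations of the pieces which glue to parallelizations $\tau_s$ of all the $E_s$, standard on the collar. The map $s\mapsto p_1(\tau_s)$ is affine.
\end{lemma}
\begin{proof}
Start with a parallelization of $E_0$. A parallelization near the boundary of a solid torus extends if and only if the induced spin structure does. This depends only on the class modulo $2$ of the meridian, which is the same for the two versions of $A_a$. This gives the first assertion.

The $(-\epsilon_j/2)$--surgery on $C_{j,l}$ is the surgery on two parallel copies with framing $-\epsilon_j$. Let $Y_s$ be the trace of these integral surgeries, starting from the $0$--surgery on $P_{q_0}$. Outside the solid tori $A_a$, it is a product with a constant parallelization. Its relative Pontrjagin number is therefore a sum of local terms, each depending on a single $s_l$. By additivity of the signature,
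\[ \sign Y_s=\sign W_q(1)-\sign W_{q_0}(1)-2|s|\sum_j\epsilon_j=-2|s|\sum_j\epsilon_j.\qedhere \]
\end{proof}

If two pieces $\alpha,\beta$ lie in $E_s$, the open subset $O_{\alpha\beta}$ of $\tC(E_s)$ above $\alpha\times\beta$ does not depend on $s$. A smooth singular simplex is \emph{small} if it lies in some $O_{\alpha\beta}$. Its \emph{type} is $(\alpha,\beta)$, where each of $\alpha,\beta$ is taken to be $X$ whenever possible. Let $\CC$ be the chain complex generated by the small simplices of all types. Let $\CC_s$ be the subcomplex generated by those whose two pieces lie in $E_s$; it computes the homology of $\tC(E_s)$. A \emph{family of chains} is a map $s\mapsto c_s\in\CC_s$, and its degree is its degree as a map to the fixed vector space $\CC$.

\begin{lemma}\label{lemfill}
Let $(c_s)$ be a family of bounded degree of null-homologous $3$--cycles in the interior of $\tC(E_s)$. There is a family $(e_s)$ of bounded degree of $4$--chains in the interior such that $\partial e_s=d(q)^2c_s$.
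\end{lemma}

This lemma is proved in Section~\ref{subtech}.

\begin{proof}[Proof of Proposition~\ref{proprational} for the Lescop invariant]
Use the same $v_i$ and $\mu_i$ for all $s$. The polynomials $\delta$ and $\Delta$ do not depend on $s$. Suitably triangulated, the cycle $b_{i,s}$ of \eqref{eqb} is thus the sum of a fixed chain and, for each $a$, of a chain which depends only on the version of $A_a$. The same holds for the chain $B_{i,s}=b_{i,s}\times[0,1]$ in a thin collar defined by the metrics. These families have degree at most $1$.

Write $\partial B_{i,s}=b_{i,s}-c_{i,s}$. The interior cycle $c_{i,s}$ is null-homologous because $b_{i,s}$ is. Lemma~\ref{lemfill} gives propagators $G_{i,s}=B_{i,s}+d(q)^{-2}e_{i,s}$ such that
\[ d(q)^2G_{i,s}=\sum_\sigma \lambda_{i,\sigma}(s)\,\sigma, \]
where the sum is finite and the coefficients $\lambda_{i,\sigma}$ have bounded degree.

We put these chains in general position for all $s$ at once. For each $i$, perturb the simplices $\sigma$ and their faces, by induction on the dimension, without moving the simplices of the $b_{i,s}$. Take the perturbation so small that each simplex stays in all the open sets $O_{\alpha\beta}$ which contain it. It then makes sense in each $\tC(E_s)$, and it changes neither the coefficients nor the boundaries of the chains. As there are finitely many $s$, a generic perturbation suits all of them.

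By multilinearity,
\[ d(q)^{3n}I_n(G_{1,s},\dots,G_{3n/2,s})=\sum_{(\sigma_i)}\Big(\prod_i\lambda_{i,\sigma_i}(s)\Big)\,I_n(\sigma_1,\dots,\sigma_{3n/2}), \]
where the sum runs over the tuples which occur together for some $s$. All the vertices of a solution counted by $I_n(\sigma_1,\dots,\sigma_{3n/2})$ lie in the pieces of the $\sigma_i$. So this count is the same in every $E_s$ which contains these pieces, and for the other $s$ the product of the coefficients vanishes. The right hand side therefore has bounded degree.

Set $r(q)=d(q)^{3n}z_n^\Les(P_q)$. By \eqref{eqLes} and Lemma~\ref{lemtau}, the map $s\mapsto r(q_0+|s|)$ has bounded degree. Choose $N$ larger than the bound. The coefficient of $s_1\cdots s_N$ vanishes, that is,
\[ \sum_{k=0}^N(-1)^{N-k}\binom Nk r(q_0+k)=0. \]
Since this holds for every $q_0$, the map $r$ is a polynomial.
\end{proof}

\subsection{Proof of the technical lemma}\label{subtech}

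We first describe the homology of the pieces. Let $m_a\subset X$ be a meridian of the curve $a$, chosen outside all the solid tori. Let $T_a$ be the middle torus of $A_a\cap X$. Let $D_a$ and $D'_a$ be disjoint parallel meridian disks of $A_a$, with boundaries on $T_a$.

The covering $\tilde V$ is contractible. Hence $H_1(\tilde X)$ and $H_2(\tilde X)$ are free $\Lambda$--modules, generated by lifts of the $m_a$ and of the $T_a$ respectively, and there is no higher homology. We have $\partial D_a=\sum_bR_{ab}(s)m_b$ in $H_1(\tilde X)$, with
\[ R(s)=\begin{pmatrix}W_{q_0}&\Xi\\-\Sigma\,\Xi^*&1\end{pmatrix}. \]
Here the column $(j,l)$ of $\Xi$ is $\zeta_j$, and $\Sigma$ is diagonal with entries $2\epsilon_js_l$. Since $W_{q_0}+\Xi\Sigma\Xi^*=W_q$, we get $\det R(s)=d(q)\Delta$ and
\[ R(s)^{-1}=\begin{pmatrix}W_q^{-1}&-W_q^{-1}\Xi\\ \Sigma\,\Xi^*W_q^{-1}&1-\Sigma\,\Xi^*W_q^{-1}\Xi\end{pmatrix}. \]
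Thus \emph{$\adj R(s)$ has degree at most $m$ in $s$}, although its size grows with $N$.

We now work in the interiors of all manifolds. For an open subset $Y$ of $E_s$, let $\widetilde{Y^2}$ be the preimage of $Y^2$ in $\widetilde{E_s^2}$. The Thom isomorphism for the sheets gives an exact sequence
\begin{equation}\label{eqGysin}
H_4(\widetilde{Y^2})\to\Lambda\otimes H_1(Y)\xrightarrow{\ S\ }H_3(\widetilde{Y^2}\setminus\text{sheets})\to H_3(\widetilde{Y^2}),
\end{equation}
where $S$ takes the small normal sphere bundle over a chain. There is also a relative version of this sequence. The homology of $\widetilde{Y^2}$ is given by the K\"unneth formula over the principal ideal domain $\Lambda$. As $H_k(\tilde E_s)=0$ for $k\ge2$, we have $H_4(\widetilde{E_s^2})=0$. So $S$ is injective for $Y=E_s$.

For $k=0,1,2$, let $\bar\Omega^k\subset\widetilde{E_s^2}$ be the open set where at most $k$ of the two points are outside $X$. Let $\Omega^k$ be the complement of the sheets in $\bar\Omega^k$. Its homology is computed by the subcomplex $\CC_s^k$ of interior simplices whose type contains at most $k$ solid tori. Set $\CC_s^{-1}=0$.

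The quotient $\CC_s^k/\CC_s^{k-1}$ is a direct sum, over types, of complexes which do not depend on $s$. In each of them, choose a $\Q$--linear map $h$ from $3$--chains to $4$--chains such that $\partial h$ is the identity on boundaries. Using the basis of simplices, we view $h$ as a single linear map, independent of $s$, which preserves types. We get the following principle.

\smallskip
$(*)$ \emph{If $c_s\in\CC_s^k$ is a cycle which bounds in $\CC_s^k/\CC_s^{k-1}$, then $c_s-\partial hc_s\in\CC_s^{k-1}$. If $(c_s)$ has bounded degree, so has $(hc_s)$.}
\smallskip

Similarly, the coordinates of the homology class of a cycle in one of these summands are given by $\Q$--linear maps independent of $s$. They have bounded degree if the cycle has.

We now reduce $(c_s)$ to zero in three steps. We shall only subtract boundaries of families of bounded degree, and multiply twice by $d(q)$. This will prove Lemma~\ref{lemfill}.

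\medskip\noindent\emph{First step.} The group $H_*(E_s,X)=\bigoplus_aH_*(A_a,A_a\cap X)$ vanishes in degrees $0$ and $1$, and it is generated by the $D_a$ in degree $2$. By excision,
\[ H_*(\bar\Omega^2,\bar\Omega^1)=\Lambda\otimes H_*(E_s,X)\otimes H_*(E_s,X). \]
This vanishes in degree $3$, and it is free on the $D_a\times D'_b$ in degree $4$. The relative version of \eqref{eqGysin} gives $H_3(\Omega^2,\Omega^1)=0$. By $(*)$, we may assume that $c_s\in\CC_s^1$.

\medskip\noindent\emph{Second step.} The sheets meet $\bar\Omega^1$ only inside $\bar\Omega^0$. Hence $H_3(\Omega^1,\Omega^0)=H_3(\bar\Omega^1,\bar\Omega^0)$. This group is the sum over $a$ of two copies of $H_3\big((A_a,A_a\cap X)\times\tilde X\big)$, according to which point lies in $A_a$. Since $c_s$ bounds in $\Omega^2$, its class in this group comes from $H_4(\bar\Omega^2,\bar\Omega^1)$. It is thus the class of
\[ \partial\sum_{a,b}u_{ab}(s)\,D_a\times D_b',\qquad u_{ab}(s)\in\Lambda, \]
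where we let $\Lambda$ act on the second point. Consider the copy where the first point lies in $A_a$. The coordinate of our class on $D_a\times m_b$ is the entry $(a,b)$ of the matrix $y(s)=u(s)R(s)$. So $y$ has bounded degree, and so has
\[ d(q)u(s)=\Delta^{-1}y(s)\adj R(s). \]
The values of this polynomial, hence its coefficients, have entries in $\Lambda$.

The chain $D_a\times D'_b$ misses the sheets and depends on at most two coordinates of $s$. Thus $\sum d(q)u_{ab}(s)\,D_a\times D'_b$ is a family of bounded degree. Subtract its boundary from $d(q)c_s$ and apply $(*)$. We may now assume that $c_s\in\CC_s^0$, a complex which does not depend on $s$.

\medskip\noindent\emph{Third step.} By the K\"unneth formula, $H_3(\widetilde{X^2})$ is generated over $\Lambda$ by the cycles $T_a\times m_b$ and $m_b\times T_a$, which miss the sheets. By \eqref{eqGysin}, the class of $c_s$ in $H_3(\Omega^0)$ is a combination of these cycles plus $S(w(s))$, with $w(s)\in\Lambda\otimes H_1(X)$. We choose this decomposition by a fixed $\Q$--linear section, so that $w$ and all the coefficients have bounded degree.

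The torus $T_a$ bounds a solid torus in $A_a$. Its products with $m_b$ miss the sheets and depend on at most one coordinate of $s$. So we can remove the terms $T_a\times m_b$ and $m_b\times T_a$.

The remaining class $S(w(s))$ vanishes in $H_3(\Omega^2)$. Since $S$ is injective for $Y=E_s$, the class $w(s)$ vanishes in $\Lambda\otimes H_1(E_s)$. Hence $w(s)=\sum_ax_a(s)\,\partial D_a$ with $x_a(s)\in\Lambda$. In coordinates, $w=x\,R|_{t=1}$, so $d(q)x=w\adj R|_{t=1}$ has bounded degree. The chain $S(D_a)$ depends only on the version of $A_a$. Subtract the boundary of $\sum_ad(q)x_a(s)S(D_a)$ from $d(q)c_s$. The result bounds in $\CC_s^0$, and $(*)$ concludes.\qed

\section{Comparison of the Kricker and Lescop invariants}\label{seccomp}

Apply Theorem~\ref{thadditive} to each $z_n^\Les$. We get
\begin{equation}\label{eqdec}
z^\Les=\Theta(z^\Kri)+c\big(|H_1(M;\Z)|\big)+g(\Al,\bl),
\end{equation}
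where $\Theta-\mathrm{id}$ raises degrees. Write $g(W)$ for the value of $g$ on the Blanchfield module defined by a hermitian matrix $W$. By Proposition~\ref{proprational}, for every admissible line, the map
\[ q\mapsto c\big(|\det W_q(1)|\big)+g(W_q) \]
is rational in each degree. We use three kinds of lines, and we argue degree by degree.

\begin{lemma}\label{lemc}
The function $c$ vanishes.
\end{lemma}
\begin{proof}
Let $p$ be a prime, and let $l\ne p$ be an odd prime. The matrices $\operatorname{diag}(k,-k)$, with $k=2+2lq$, form an admissible line with trivial Blanchfield modules. So there is a rational function $r$ such that $c(|k|)=r(k)$ for $k\equiv2\bmod 2l$. This progression is stable under multiplication by $u=p^{l-1}$. Hence $r(uk)-r(k)=c(u)$ as rational functions of $k$. The Laurent expansion at infinity of the left hand side has no constant term. Therefore $(l-1)c(p)=c(u)=0$.
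\end{proof}

\begin{lemma}\label{lemsign}
We have $g(\Al,-\bl)=g(\Al,\bl)$.
\end{lemma}
\begin{proof}
Let $W$ define $(\Al,\bl)$. Adding diagonal entries $\pm1$, we may assume that $\sign W(1)=0$. The line $W_q=(2q+1)W$ is then admissible, so $q\mapsto g(W_q)$ is rational. If $2q+1$ is a square, then $W_q$ is congruent to $W$ over $\Lambda$. Hence $g(W_q)$ is constant. Take $q=-1$.
\end{proof}

\begin{lemma}\label{lemAlex}
The value $g(\Al,\bl)$ depends only on the Alexander polynomial.
\end{lemma}
\begin{proof}
Let $B$ be a finitely generated $\Lambda$--module killed by $\delta$, and let $A$ be a square presentation matrix of $B$ with entries in $\Ztt$. Set
\[ \mathrm H(A)=\begin{pmatrix}0&A\\A^*&0\end{pmatrix},\qquad \eta(B)=g(\mathrm H(A)). \]
By the Smith normal form, two choices of $A$ are equivalent over $\Lambda$ after adding identity blocks. The corresponding matrices $\mathrm H(A)$ are then congruent. So $\eta$ is well defined, and it is additive under direct sum. If $W$ defines $(\Al,\bl)$, then $\mathrm H(W)$ is congruent over $\Q$ to $W\oplus(-W)$. Lemma~\ref{lemsign} gives $2g(\Al,\bl)=\eta(\operatorname{coker}W)$.

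Let $a,b\in\Ztt$ be such that $ab$ divides $\delta$ in $\Lambda$, and set $A_q=\left(\begin{smallmatrix}a&2q\\0&b\end{smallmatrix}\right)$. The line $\mathrm H(A_q)$ is admissible. The cokernel of $A_q$ is $\Lambda/(ab)$ if $q\ne0$, and $\Lambda/(a)\oplus\Lambda/(b)$ if $q=0$. By rationality,
\[ \eta\big(\Lambda/(ab)\big)=\eta\big(\Lambda/(a)\big)+\eta\big(\Lambda/(b)\big). \]
Decomposing $\operatorname{coker}W$ into cyclic modules, we get $2g(\Al,\bl)=\sum_\varpi n_\varpi\,\eta(\Lambda/(\varpi))$, where $\prod\varpi^{n_\varpi}$ is the factorization of $\det W$ into irreducibles of $\Lambda$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmain} and Corollary~\ref{corLescop}]
The formula follows from \eqref{eqdec} and Lemmas~\ref{lemc} and~\ref{lemAlex}. Uniqueness follows from Theorem~\ref{thadditive}.

Let $\iota$ multiply the degree $n$ part by $(-1)^{n/2}$. Apply the formula to $(-M,-K)$, which has the same Alexander module as $(M,K)$. Lemma~\ref{lemmirror} gives $z^\Les=\iota\Theta\iota(z^\Kri)+\iota F(\Delta)$. By uniqueness, $\iota\Theta\iota=\Theta$ and $\iota F=F$. These are the assertions on degrees. In particular,
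\begin{equation}\label{eqlow}
z_2^\Les=z_2^\Kri,\qquad z_4^\Les=z_4^\Kri+F_4(\Delta).
\end{equation}
The corollary follows, since $\Theta$ induces an automorphism of each $\PP_{\le n}(\delta)$.
\end{proof}

\section{Cyclic covers of the trefoil}\label{sectrefoil}

In this section, $\delta=t-1+t^{-1}$. We distinguish the two invariants by their behaviour under coverings. This is suggested by the formula of Garoufalidis and Kricker \cite{GK2} for the LMO invariant of cyclic branched covers, which involves a twisting correction. Configuration counts need no such correction.

For a positive integer $p\equiv1\bmod6$, let $\Sigma_p$ be the $p$--fold cyclic cover of $S^3$ branched along a trefoil, and let $K_p$ be the branch knot. Then $\Sigma_p$ is the Brieskorn sphere $\Sigma(2,3,p)$ up to orientation. Since $t^p=t$ modulo $\delta$, the Alexander module of $(\Sigma_p,K_p)$ is $\Lambda/(\delta)$.

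The $\mathfrak{sl}_2$ weight system sends the LMO invariant of an integral homology sphere to its Ohtsuki series $\mathrm{Oh}\in\Q[[h]]$, where the quantum parameter is $e^h$; see \cite{KLO}. Let $\omega:\PP_4(\delta)\to\Q$ be the evaluation at $t=1$ followed by this weight system. Then $\omega(z_4^\Kri(\Sigma_p,K_p))$ is the coefficient of $h^2$ in $\log\mathrm{Oh}(\Sigma_p)$.

\begin{lemma}\label{lemBries}
We have $\omega\big(z_4^\Kri(\Sigma_p,K_p)\big)=p^2-1$.
\end{lemma}
\begin{proof}
Set $\phi(y)=\sinh(y)/y$. Expanding the Gaussian integral in the formula of Lawrence and Rozansky for Seifert spheres \cite{LR} gives
\[ \mathrm{Oh}(\Sigma_p)=\frac{e^{\kappa h}}{\phi(h/2)}\left\langle\frac{\phi(y/2)\,\phi(y/3)\,\phi(y/p)}{\phi(y)}\right\rangle, \]
where $\kappa\in\Q$ and the bracket is linear with $\langle y^{2k}\rangle=(2k+1)!!\,(\pm3ph)^k$. We have $\log\phi(y)=y^2/6-y^4/180+\cdots$. Set $A=2^{-2}+3^{-2}+p^{-2}-1$ and $B=2^{-4}+3^{-4}+p^{-4}-1$. Then $A^2-B=\frac43-\frac{23}{18p^2}$, and the coefficient of $h^2$ in the logarithm is
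\[ 9p^2\,\frac{A^2-B}{12}-\frac1{24}=p^2-1.\qedhere \]
\end{proof}

\begin{lemma}\label{lemcover}
There is an integer $e>0$ such that $e\,\omega\big(z_4^\Les(\Sigma_p,K_p)\big)\in p\Z$ for all $p\equiv1\bmod6$.
\end{lemma}
\begin{proof}
Let $E$ be the exterior of the trefoil, and let $E_p$ be its $p$--fold cyclic cover. We have $\tilde E_p=\tilde E$, with deck transformation $t^p$. The data of Section~\ref{subLes} for $E$ give data for $E_p$: lift the $\mu_i$, and compose the collar embedding, $\tau$ and the $v_i$ with the linear map which divides heights by $p$. We choose the $v_i$ so that the resulting vectors are generic for all $p$.

Fix propagators $G_1,\dots,G_6$ for $E$ in general position. As the solutions stay away from the boundary, we may assume that the $G_i$ are products in a thin invariant collar. Let $\hat C$ be the blow-up of $\widetilde{E_p^2}=\tilde E^2/p\Z$ along all the translates of the diagonal by powers of $t$. It is a $p$--fold cover of $\tC(E)$. Blowing down the sheets whose index is not in $p\Z$ gives $\tC(E_p)$.

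Let $\hat G_i$ be the preimage of $G_i$ in $\hat C$, multiplied by $\delta(t^p)/\delta(t)\in\Ztt$. With the lifted data,
\[ \partial\hat G_i=\delta(t^p)\,\pi_\tau^{-1}(v_i)-\delta(t^p)J_\delta(t)\,UE_p|_{\mu_i}. \]
Near a sheet whose index is not in $p\Z$, the chain $\hat G_i$ is a multiple of $UE_p|_{\mu_i}\times[0,1]$. It blows down to a bundle of $3$--balls over $\mu_i$, and this part of the boundary disappears. From $\prod_{\xi^p=1}\delta(\xi t)=\delta(t^p)$, we get $\frac1p\sum_{\xi^p=1}J_\delta(\xi t)=J_\delta(t^p)$. So the terms of $\delta(t^p)J_\delta(t)$ with exponents in $p\Z$ add up to $\delta(t^p)J_\delta(t^p)$. Hence the blow-down $G_i^{(p)}$ of $\hat G_i$ is a propagator for $E_p$.

A solution for the $G_i^{(p)}$ in the compactified configuration space projects to such a solution for the $G_i$. Indeed, $G_i^{(p)}$ meets the blown-down sheets only along $\mu_i$, where all directions belong to the support of $G_i$. Thus every solution lies above one of the transverse interior solutions for $E$, and the $G_i^{(p)}$ are in general position. Their multiplicities are integral combinations of those of the $G_i$. Since $\delta(1)=1$, each solution contributes to $\omega(I_4)$ an element of $\frac1e\Z$, with $e$ independent of $p$. The group $\Z/p\Z$ acts freely on the solutions and preserves their contributions. We conclude using $\alpha_4=0$.
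\end{proof}

\begin{proof}[Proof of Theorem~\ref{thsharp}]
By \eqref{eqlow} and the two lemmas, $e\big(p^2-1+\omega(F_4(\delta))\big)$ lies in $p\Z$. So $e\big(\omega(F_4(\delta))-1\big)$ is divisible by infinitely many integers $p$, and $\omega(F_4(\delta))=1$. With \eqref{eqlow}, this shows that $Z_4^\Les\ne Z_4^\Kri$ on the trefoil.

For the last assertion, we may assume $n\ge4$. Let $\beta\in\mathcal B$ be the class of the Blanchfield module of the trefoil. As $\Phi_n$ is surjective, there are pairs $P,P'$ with $\Phi_n(P-P')=(0,0,k\beta)$ for some $k>0$. They have the same $Z^\Kri_{\le n}$, while $z_4^\Les(P)-z_4^\Les(P')=kF_4(\delta)\ne0$.
\end{proof}

\section{Rational homology spheres}\label{secspheres}

The KKT invariant \cite{KT,Les3} is defined as in Section~\ref{subLes}, with the following simplifications. The exterior $E$ is replaced by $M\setminus\{\infty\}$, which is identified with $\R^3$ near infinity. There is no covering, and $b_i=\pi_\tau^{-1}(v_i)$, where $\pi_\tau$ is the limit of the Gauss map when a point goes to infinity.

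We use three known facts. Both $z^\KKT=\log Z^\KKT$ and $z^\LMO=\log Z^\LMO$ are additive under connected sum; see \cite{Les3} for the former. For each connected diagram $D$, there is a linear combination of integral homology spheres on which both are equal to $D$ plus terms of higher degree \cite{Le,KT,Les3}. Finally, two $\Q$--spheres with the same $|H_1|$ and the same $Z^\LMO_{\le n}$ have the same $Z^\KKT_{\le n}$ \cite{Mas,M2}.

\begin{proof}[Proof of Theorem~\ref{thKKT}]
As in the proof of Theorem~\ref{thadditive}, these facts give
\[ z^\KKT=\Theta_0(z^\LMO)+c\big(|H_1(M;\Z)|\big), \]
where $\Theta_0-\mathrm{id}$ raises degrees and $c(kk')=c(k)+c(k')$.

The proof of Proposition~\ref{proprational} applies to lines of symmetric integral matrices, with $V=\R^3$, $\Lambda=\Q$ and $\delta=\Delta=1$. Indeed, the neighborhood of infinity lies in the fixed piece $X$, so the cycles $b_{i,s}$ still have degree at most $1$. The groups $H_1(X)$ and $H_2(X)$ still have bases $(m_a)$ and $(T_a)$, and $E_s$ is rationally acyclic, so Section~\ref{subtech} is unchanged. Thus both invariants are rational in each degree along the lines $\operatorname{diag}(k,-k)$ used in Lemma~\ref{lemc}. The proof of that lemma gives $c=0$.
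\end{proof}

\begin{thebibliography}{AM2}

\bibitem[AM1]{AM1} B.~Audoux and D.~Moussard, \emph{Toward universality in degree 2 of the Kricker lift of the Kontsevich integral and the Lescop equivariant invariant}, arXiv:1710.09730.

\bibitem[AM2]{AM2} B.~Audoux and D.~Moussard, \emph{A universal finite type invariant of knots in homology $3$--spheres}, arXiv:2209.00473.

\bibitem[GK1]{GK1} S.~Garoufalidis and A.~Kricker, \emph{A rational noncommutative invariant of boundary links}, Geom. Topol. 8 (2004).

\bibitem[GK2]{GK2} S.~Garoufalidis and A.~Kricker, \emph{Finite type invariants of cyclic branched covers}, Topology 43 (2004).

\bibitem[GR]{GR} S.~Garoufalidis and L.~Rozansky, \emph{The loop expansion of the Kontsevich integral, the null-move and $S$--equivalence}, Topology 43 (2004).

\bibitem[Kri]{Kri} A.~Kricker, \emph{The lines of the Kontsevich integral and Rozansky's rationality conjecture}, arXiv:math/0005284.

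\bibitem[KT]{KT} G.~Kuperberg and D.~Thurston, \emph{Perturbative $3$--manifold invariants by cut-and-paste topology}, arXiv:math/9912167.

\bibitem[KLO]{KLO} T.~Kuriya, T.~T.~Q.~Le and T.~Ohtsuki, \emph{The perturbative invariants of rational homology $3$--spheres can be recovered from the LMO invariant}, J. Topol. 5 (2012).

\bibitem[LR]{LR} R.~Lawrence and L.~Rozansky, \emph{Witten--Reshetikhin--Turaev invariants of Seifert manifolds}, Comm. Math. Phys. 205 (1999).

\bibitem[Le]{Le} T.~T.~Q.~Le, \emph{An invariant of integral homology $3$--spheres which is universal for all finite type invariants}, in Solitons, geometry, and topology: on the crossroad, Amer. Math. Soc., 1997.

\bibitem[LM]{LM} T.~T.~Q.~Le and J.~Murakami, \emph{Parallel version of the universal Vassiliev--Kontsevich invariant}, J. Pure Appl. Algebra 121 (1997).

\bibitem[Les1]{Les1} C.~Lescop, \emph{Invariants of knots and $3$--manifolds derived from the equivariant linking pairing}, in Chern--Simons gauge theory: 20 years after, Amer. Math. Soc., 2011; arXiv:1001.4474.

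\bibitem[Les2]{Les2} C.~Lescop, \emph{A universal equivariant finite type knot invariant defined from configuration space integrals}, arXiv:1306.1705.

\bibitem[Les3]{Les3} C.~Lescop, \emph{Invariants of links and $3$--manifolds from graph configurations}, arXiv:2001.09929.

\bibitem[Mas]{Mas} G.~Massuyeau, \emph{Splitting formulas for the LMO invariant of rational homology three-spheres}, Algebr. Geom. Topol. 14 (2014).

\bibitem[M1]{M1} D.~Moussard, \emph{On Alexander modules and Blanchfield forms of null-homologous knots in rational homology spheres}, J. Knot Theory Ramifications 21 (2012).

\bibitem[M2]{M2} D.~Moussard, \emph{Finite type invariants of rational homology $3$--spheres}, Algebr. Geom. Topol. 12 (2012).

\bibitem[M3]{M3} D.~Moussard, \emph{Splitting formulas for the rational lift of the Kontsevich integral}, Algebr. Geom. Topol. 20 (2020).

\bibitem[M4]{M4} D.~Moussard, \emph{Finite type invariants of knots in homology $3$--spheres with respect to null LP--surgeries}, Geom. Topol. 23 (2019); arXiv:1710.08140.

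\end{thebibliography}

\end{document}
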